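\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ep}{\epsilon}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[Bounded Embedded Minimal Hypersurfaces]
{Complete Bounded Embedded Minimal Hypersurfaces in Hyperbolic and Euclidean Spaces of Every Dimension}
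\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{53A10, 53C42}

\begin{abstract}
We assemble stable pieces of catenoids into complete minimal hypersurfaces which are both bounded and embedded. There are two main results.
\begin{enumerate}
\item For every $n\geq2$, every ball of $\H^{n+1}$, $\R^{n+1}$ or $\mathbb S^{n+1}$ contains a complete embedded minimal hypersurface. Thus Calabi's conjecture fails for embedded hypersurfaces in every dimension.
\item In a Riemannian $3$-manifold of revolution, every sufficiently thin tube around an orbit contains a complete minimal surface of infinite genus which is properly embedded in the tube.
\end{enumerate}
The main tool is a desingularization theorem for many minimal sheets meeting along a closed curve.
\end{abstract}

\maketitle

%====================================================================
\section{Introduction}

Wang \cite{Wan16} determined which spherical catenoids and helicoids of $\H^3$ are stable, and compared these surfaces with the Euclidean ones, which are singled out by strong uniqueness theorems for complete embedded minimal surfaces. The most basic rigidity statement one could hope for, in either geometry, is that such a surface cannot stay in a ball. Calabi \cite{Cal66} conjectured that a complete minimal hypersurface of $\R^{n+1}$ is always unbounded. The following is known.
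\begin{enumerate}
\item There are complete \emph{immersed} minimal surfaces in a slab of $\R^3$ (Jorge and Xavier \cite{JX80}) and in a ball (Nadirashvili \cite{Nad96}). Yau \cite{Yau00} then asked whether bounded examples can be embedded.
\item A complete \emph{embedded} minimal surface in $\R^3$ is proper, hence unbounded, if it has finite topology (Colding and Minicozzi \cite{CM08}), positive injectivity radius \cite{MR06}, or finite genus and countably many ends \cite{MPR21}. Bounded embedded surfaces of infinite genus have been conjectured to exist; see \cite[\S1]{MPR21}.
\item In $\H^3$ there is a complete embedded minimal plane which is not proper (Coskunuzer \cite{Cos11}).
\item For $n\geq3$ there is a complete embedded minimal hypersurface of $\R^{n+1}$ which is not proper (Aryan and McWeeney \cite{AM26}). The case of bounded geometry in $\R^4$ is studied in \cite{AMT26}.
\end{enumerate}

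We show that there is no dimension in which embeddedness saves Calabi's conjecture.

\begin{theorem}\label{thm:main}
Let $n\geq2$. Every ball of $\H^{n+1}$, $\R^{n+1}$ or $\mathbb S^{n+1}$ contains a smooth domain $U$ and a complete, connected, noncompact minimal hypersurface which is properly embedded in $U$.
\end{theorem}

\begin{remark}
For $n\geq3$ the hypersurface is diffeomorphic to $\Sigma\times S^{n-2}$, where $\Sigma$ has infinite genus. We do not know whether there are examples of finite topology when $n\geq3$.
\end{remark}

Let $P\subset\R^2$ be open, let $S^1=\R/2\pi\Z$, and let
\begin{equation}\label{eq:metric}
M=P\times S^1,\qquad g=g_P+\mu^2d\theta^2,
\end{equation}
where $g_P$ is any smooth metric and $\mu$ any smooth positive function on $P$. Fix $o\in P$, and let $D_r$ be the open disk of radius $r$ about $o$ for the metric $\mu^2g_P$. Theorem~\ref{thm:main} is deduced from the next result, and for this deduction it is essential that $g_P$ and $\mu$ are arbitrary.

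\begin{theorem}\label{thm:three}
For all sufficiently small $R>0$ there is a complete connected minimal surface of infinite genus which is properly embedded in $D_R\times S^1$.
\end{theorem}

The analytic input is the following gluing theorem. Networks are defined in \S\ref{sub:networks} and towers in \S\ref{sub:towers}.

\begin{theorem}\label{thm:glue}
Let $F:S\to M$ be a nondegenerate minimal network whose junctions carry towers. For all large $m$ there is a nondegenerate symmetric minimal immersion $X_m:\Sigma_m\to M$, bounded by the outer boundary of $F$, in which each junction is replaced by $m$ periods of a tower. Moreover:
\begin{enumerate}
\item $X_m\to F$ smoothly away from the edges of $S$, and the rest of $X_m(\Sigma_m)$ converges to the junctions.
\item Consider the part of $\Sigma_m$ formed by one tower and fixed thin collars of the adjacent faces. If the towers along that junction are embedded, this part is embedded. If they are good, its only multiple points are transverse double points, along curves making an angle less than $\pi/3$ with the junction.
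\end{enumerate}
\end{theorem}

\begin{remark}
The closest earlier work is that of Kapouleas. He desingularized coaxial catenoids in \cite{Kap97}, and stated a general theorem for two crossing sheets, with an outline of proof, in \cite[Theorem 3.1]{Kap11}. In \cite[\S1]{Kap11} he proposed desingularization as an approach to the embedded Calabi--Yau problem and identified triple points as the obstacle. We do not use these theorems. Our towers are immersed relatives of the saddle towers of Karcher \cite{Kar88} and of the arrays of Scherk surfaces of Traizet \cite{Tra96}. Cutting a surface into hemispheres to study its Jacobi operator is an idea of Montiel and Ros \cite{MoR91}. Lemma~\ref{lem:conservation} is a conservation law in the manner of Whitham \cite{Whi65}. The gain of length $\sqrt\delta$ in a shell of width $\delta$ is the mechanism of \cite{Nad96}.
\end{remark}

\noindent\textbf{Outline of the proofs.}
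Theorem~\ref{thm:main} follows from Theorem~\ref{thm:three} by the reduction of Hsiang and Lawson \cite{HL71}.

For Theorem~\ref{thm:three}, we start with an embedded minimal surface bounded by round circles on $\partial D_r\times S^1$. Through each circle we pass two stable catenoidal bands, almost tangent to this torus, and take each with a large multiplicity. These heavy bands can bend the old sheet while hardly moving themselves, so the old surface is hardly disturbed. After finitely many bends all outgoing sheets are almost tangential. Two applications of Theorem~\ref{thm:glue} give an embedded surface reaching $\partial D_{r+\delta}\times S^1$, on which it costs length $c\sqrt\delta$ to cross the new shell. No triple points occur. We iterate with $\sum\delta<\infty$ and $\sum\sqrt\delta=\infty$.

For Theorem~\ref{thm:glue}, we build an approximate solution of high order in $1/m$ and show that its Jacobi operator has a uniformly bounded inverse. The reason is that our towers are tiled by hemispheres.

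\medskip
\noindent\textbf{Plan of the paper.}
\begin{itemize}
\item \S\ref{sec:prelim} introduces bands, networks and towers.
\item \S\ref{sec:glue} contains the proof of Theorem~\ref{thm:glue}.
\item \S\ref{sec:extension} carries out the inductive step.
\item \S\ref{sec:complete} contains the proofs of Theorems~\ref{thm:three} and~\ref{thm:main}.
\item \S\ref{sec:technical} proves the three lemmas on towers stated in \S\ref{sub:towers}.
\end{itemize}

%====================================================================
\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We work in the manifold \eqref{eq:metric}. Its coordinates identify each tangent space with $\R^3$ and allow us to add small vectors to points. Let $\iota$ be the reflection $\theta\mapsto-\theta$. An immersion $X$ is \emph{symmetric} if $X\circ\iota=\iota\circ X$ for an involution of its domain, also written $\iota$, which preserves each boundary component. Symmetric vector fields are defined by the same equation.

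We write the mean curvature vector as $HN$, and identify normal fields with functions by a local choice of unit normal $N$. The Jacobi operator is $\Lcal=\Delta+|A|^2+\Ric(N,N)$, and $Q(\phi,\phi')=-\int\phi'\Lcal\phi$ is the associated bilinear form on $H^1_0$. The derivative of $H$ in the direction $W=\phi N+T$, with $T$ tangent, is
\begin{equation}\label{eq:linearization}
H'(X)W=\Lcal\phi+dH(T).
\end{equation}

\subsection{Catenoidal bands}\label{sub:bands}
The area of a \emph{band} $c\times S^1$ is $2\pi$ times the length of $c$ in the metric $\mu^2g_P$. From now on geodesics and distances in $P$ refer to this metric. A band is minimal exactly when $c$ is a geodesic. In $\H^3$ minimal bands are pieces of spherical catenoids or of planes.

Let $d$ be the distance to $o$. Take $R$ so small that the disks $\overline D_r$, $r\leq R$, are smooth and strictly convex, and geodesics in $\overline D_R$ have no conjugate points. The first Dirichlet eigenfunction of a band is rotationally invariant, so every minimal band over $\overline D_R$ is strictly stable. Put $\T_r=\overline D_r\times S^1$. Along a unit speed geodesic in $\{R/4\leq d\leq R\}$ we have
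\begin{equation}\label{eq:convex}
0\leq\ddot d\leq C .
\end{equation}

\subsection{Minimal networks}\label{sub:networks}

\begin{definition}
A \emph{minimal network} is a smooth symmetric minimal immersion $F:S\to M$ of a compact surface, whose components are called \emph{faces}, with the following structure. The boundary circles of $S$ are divided into \emph{edges} and the \emph{outer boundary}. There are finitely many disjoint closed curves in $M$, the \emph{junctions}, each a graph over $S^1$, and $F$ maps each edge diffeomorphically onto a junction. Along each junction the inward unit conormals $e_j$ of the edges span the normal plane and satisfy $\sum_je_j=0$.
\end{definition}

A \emph{variation} is a symmetric vector field $W$ along $F$ which vanishes on the outer boundary and takes the same values on all the edges at a junction. Put
\begin{equation}\label{eq:network operator}
\mathcal PW=\Big(\Lcal\inner WN,\ \delta_W\textstyle\sum_je_j\Big).
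\end{equation}
The second entry is a normal field along the junctions. The network is \emph{nondegenerate} if $\mathcal PW=0$ implies $\inner WN=0$. This includes the case of a smooth surface without junctions.

The operator $\mathcal P$ depends only on $\phi=\inner WN$. It is the operator of the second variation of area, which equals $\int|\nabla\phi|^2$ plus lower order terms. So it defines a self-adjoint elliptic boundary problem. On a nondegenerate network, $\mathcal PW$ can therefore be any prescribed smooth symmetric pair, and the implicit function theorem applies in $C^{2,\alpha}$. As unknowns one takes the displacement of the junctions, extended to the faces by a cutoff, and a normal displacement vanishing on $\partial S$. The solutions are smooth, by difference quotients along the junctions and elliptic regularity; compare \cite{KNS78}.

\subsection{Towers}\label{sub:towers}
Let $0<p_1<\dots<p_k$ and $0<q_1<\dots<q_k$, and put
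\begin{equation}\label{eq:omega}
\omega=\bigg(1+\sum_{j=1}^k(-1)^j\Big(\frac w{w-p_j}+\frac w{w+q_j}\Big)\bigg)\frac{dw}w .
\end{equation}
This form has $2k+2$ simple poles, with residues $\pm1$. Let $\Omega$ be the Riemann sphere punctured at them. Suppose that the zeros of $\omega$ are $2k$ distinct points $z_j,\bar z_j$. For a unit vector $e_0\in\C$ let
\[
G=e_0\prod_{j=1}^k\frac{1-w/z_j}{1-w/\bar z_j}.
\]
The form $G\omega$ has simple poles at the punctures and no other poles. Its residues are unit vectors, the \emph{wing directions}, and the residues of $\omega/G$ are their conjugates. Hence the equations
\[
2\partial f=-G\omega,\qquad 2\partial\bar f=-\omega/G,\qquad h=\operatorname{Im}\int\omega
\]
define a conformal minimal immersion $Y=(f,h):\Omega\to\C\times S^1$, with stereographic Gauss map $\ii G$. We normalize $h=0$ on $(0,p_1)$. Then $w\mapsto\bar w$ preserves $f$ and changes the sign of $h$. The end with direction $e_j$ has conformal coordinates $(\rho,h)\in[0,\infty)\times S^1$ in which
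\begin{equation}\label{eq:end}
f=\rho e_j+\text{const}+O(e^{-\rho}).
\end{equation}
We put $\rho=0$ off the ends. A function is \emph{decaying} if it and all its derivatives are $O(e^{-c\rho})$ for every $c<1$.

\begin{definition}
We call $Y$ a \emph{tower} if the critical points of $G$ are simple, real and different from the punctures. A tower is \emph{good} if its wing directions are distinct and its only multiple points are transverse double points, along curves making an angle less than $\pi/4$ with the $h$-axis.
\end{definition}

For $k=1$ the zeros are $\pm\ii\sqrt{p_1q_1}$, and we get Scherk's singly periodic surfaces. They are embedded, and their wing directions are $\pm e_0,\pm e$, where $e$ is any unit vector independent of $e_0$. We also need towers with many wings.

\begin{lemma}\label{lem:chain}
For every $\beta\in(0,1)$ there is $\eta=\eta(\beta)>0$, independent of $k$, with the following property. Let $e_0,e_\infty,e_1^\pm,\dots,e_k^\pm\in\C$ be unit vectors with sum zero. Put
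\[
\Phi_j=e_0+\sum_{l\leq j}(e_l^++e_l^-),\qquad \alpha_j^\pm=\pm\arg(e_j^\pm/e_0),
\]
and suppose that
\begin{enumerate}
\item[(a)] $|\Phi_j-e_0|<\eta$ for all $j$, and $|\Phi_j|<1$ for $0<j<k$;
\item[(b)] $\beta<\alpha_j^\pm<\pi-\beta$ for all $j$;
\item[(c)] for each sign the $\alpha_j^\pm$ are distinct, and $\alpha_j^\pm<\alpha_{j+2}^\pm$.
\end{enumerate}
Then these vectors are the wing directions of a good tower, which depends smoothly on them.
\end{lemma}

The critical values of $G$ lie on the unit circle. So the Gauss map $N=(N_1,N_2,N_3)$ of a tower sends each component $\sigma$ of $\{N_3\neq0\}$ conformally onto a hemisphere. We call these components \emph{cells}. Let $dA_G$ be the spherical area form, and put $\sigma_L=\sigma\cap\{\rho\leq L\}$. For functions on $\sigma_L$ let
\[
Q_\sigma(u)=\int|\nabla u|^2dA-2\int u^2dA_G,\qquad
\|u\|_\sigma^2=\int|\nabla u|^2dA+\int u^2dA_G .
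\]
Integration along the ends gives
\begin{equation}\label{eq:hardy}
\int_{\sigma\cap\{\rho=\rho_0\}}u^2\,dh\leq C(1+\rho_0)\|u\|_\sigma^2,\qquad 0<\rho_0\leq L .
\end{equation}

\begin{lemma}\label{lem:cell}
If $L$ is large and $\int_{\sigma_L}v\,dA_G=0$, there is a horizontal vector $V\in\C$ with
\[
Q_\sigma(v)\geq c\,\|v-\inner VN\|_\sigma^2-Ce^{-L}|V|^2 .
\]
The constants are uniform on compact families of towers.
\end{lemma}

\begin{lemma}\label{lem:tower jacobi}
Let $\psi$ be a decaying function on a tower with $\int\psi N\,dA=0$. Then $\Lcal u=\psi$ has a solution which is a constant plus a decaying function on each end. It can be chosen to depend smoothly on parameters.
\end{lemma}

Identify the normal planes of a junction with $\C$ by projecting and orthonormalizing the coordinate frame of $P$. The conormals then become even functions of $\theta$. The junction \emph{carries towers} if its conormals are the wing directions of a smooth family of towers which is even in $\theta$.

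We parametrize such a family on a fixed surface $\Omega$, so that the cells, the end coordinates and the conjugation do not depend on $\theta$. This is possible locally, because $\{|G|=1\}$ has only transverse crossings. A partition of unity then gives a connection over the parameter space which preserves these structures. An even loop retraces itself, so parallel transport along it is even and periodic.

%====================================================================
\section{Desingularization of Minimal Networks}\label{sec:glue}

This section proves Theorem~\ref{thm:glue}. We describe the construction at one junction $\gamma$. It is made at all junctions simultaneously. Constants may depend on the network, but not on $\ep=1/m$.

\subsection{Functions of two scales}
Let $I>0$ be the integral of $N_3^2$ over the tower attached to a point of $\gamma$. Parametrize $\gamma$ by $t\in S^1$ so that $\gamma(-t)=\iota\gamma(t)$ and
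\begin{equation}\label{eq:parametrization}
|\gamma'(t)|^2I(t)=J_0\quad\text{is constant.}
\end{equation}
Write the towers as $Y_t=(f_t,h+\tilde h_t)$, where $h:\Omega\to S^1$ is fixed and the real function $\tilde h_t$ vanishes on the ends. Put $y_t=|\gamma'|f_t+\tilde h_t\gamma'\in\R^3$. Then $h\gamma'+y_t$ is a copy of $Y_t$ with period $2\pi\gamma'(t)$.

On the collar of the $j$-th edge choose symmetric coordinates $(s,t)\in[0,2s_0]\times S^1$ with $F=\gamma$ and $\partial_sF=|\gamma'|e_j$ at $s=0$. The surface $\Sigma_m$ is obtained from $S$ by replacing the collars with
\[
\{(t,y)\in S^1\times\Omega\ :\ mt=h(y),\ \ep\rho(y)\leq2s_0\},
\]
whose ends are identified with the collars by $s=\ep\rho$.

Let $\chi$ be a function of $\rho$ which equals $0$ for $\rho\leq1$ and $1$ for $\rho\geq2$, extended by $1$ over the faces. Let $\Scal$ be the space of decaying functions of $(\ep,t,y)\in[0,\ep_0]\times S^1\times\Omega$ which vanish where $\ep\rho\geq s_0$. Any decaying function is turned into an element of $\Scal$ by a cutoff $\chi_0(\ep\rho)$ equal to $1$ near $0$. Let $\Acal$ consist of the functions
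\[
u=\chi u^o+u^i,\qquad u^o\in C^\infty([0,\ep_0]\times S),\quad u^i\in\Scal,
\]
and let $\Bcal=\Acal+\ep^{-1}\Scal$. The space $\Acal$ is closed under composition with smooth functions, $\Scal$ is an ideal in it, and $\Bcal$ is an $\Acal$-module. An element $\psi\in\Bcal$ has an \emph{outer symbol}, its limit as $\ep\to0$ on the faces. It also has a decaying \emph{inner symbol}, the limit of $\ep\psi$ at fixed $(t,y)$. Both symbols vanish if and only if $\psi\in\ep\Bcal$.

At fixed $(t,y)$, an element of $\Acal$ has an expansion $W=W_0+\ep W_1+O(\ep^2)$. Let $\Acal^1$ be the subspace on which $W_0$ depends only on $t$. For $W\in\Acal^1$, the function $\overline W=W^o|_{\ep=0}$ equals $W_0$ on every edge at $\gamma$, and on the $j$-th end
\begin{equation}\label{eq:matching}
W_1=\rho\,\partial_s\overline W|_{s=0}+c_j(t)+\text{decaying}.
\end{equation}
Conversely, any $\overline W$, $W_0$, $W_1$ related in this way come from an element of $\Acal^1$, for instance
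\[
\chi\overline W+(1-\chi)W_0+\ep\chi_0\big(W_1-\chi\rho\,\partial_s\overline W|_{s=0}\big).
\]

A vector field $v$ on $\Omega$, constant on the ends, gives the derivative $D_v=\ep^{-1}v+dh(v)\partial_t$ along $\Sigma_m$. On the collars, $v=\partial_\rho$ and $v=\partial_h$ give the coordinate derivatives in $s$ and $t$. These operators map $\Acal^1$ to $\Acal$, and $\Acal$ to $\Bcal$.

Call a symmetric map $X$ of class $\Acal^1$ \emph{adapted} if $\overline X=F$, if $X_1-y_t$ depends only on $t$, and if $X=F$ on the outer boundary. Adapted maps exist by \eqref{eq:end} and \eqref{eq:matching}. For small $\ep$ they are immersions, because their derivatives are close to those of a tower where $\rho$ is bounded, and to those of $F$ where $\rho$ is large.

The mean curvature is affine in the second derivatives, with coefficients depending smoothly on the first jet. Hence $H(X)\in\Bcal$ for every $X\in\Acal^1$ near an adapted map. Its outer symbol is the mean curvature of $\overline X$. Its inner symbol is the mean curvature of the \emph{inner surface}
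\[
y\mapsto h(y)X_0'(t)+X_1(t,y)\quad\text{in the flat manifold }(\R^3,g_{X_0(t)})/2\pi\Z X_0'(t).
\]
In particular $H(X)\in\ep\Bcal$ if $X$ is adapted. By Taylor's formula, for $W\in\Acal^1$ and $j\geq1$,
\begin{equation}\label{eq:taylor}
H(X+\ep^jW)-H(X)-\ep^jH'(X)W\in\ep^{2j}\Bcal .
\end{equation}
We write $N_t$ and $dA_t$ for the normal and area form of the inner surface.

\subsection{Approximate solutions}

\begin{lemma}\label{lem:step}
Let $X$ be adapted. Let $\psi\in\Bcal$ be symmetric, with symbols $\psi^o$ and $\psi^i$, and suppose that
\begin{equation}\label{eq:obstruction}
\int_\Omega\psi^i\inner{N_t}{\gamma'}\,dA_t=0\quad\text{for all }t .
\end{equation}
Then there is a symmetric $W\in\Acal^1$, vanishing on the outer boundary, with $H'(X)W-\psi\in\ep\Bcal$.
\end{lemma}

\begin{proof}
For any inner surface, minimal or not, the divergence theorem gives $\int HN_t\,dA_t=2\pi|X_0'|\sum e_j$, where the $e_j$ are the conormals of $\overline X$. Differentiating this identity, we get
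\[
\int_\Omega(H'(X)W)^iN_t\,dA_t=2\pi|\gamma'|\,\delta_{\overline W}\sum e_j .
\]
By \eqref{eq:obstruction} and nondegeneracy there is a variation $\overline W$ with
\[
\mathcal P\overline W=\Big(\psi^o,\ \frac1{2\pi|\gamma'|}\int\psi^iN_t\,dA_t\Big).
\]
Extend it to $W\in\Acal^1$. Then $\psi-H'(X)W$ has zero outer symbol, and its inner symbol is orthogonal to the components of $N_t$. By Lemma~\ref{lem:tower jacobi} this inner symbol is $\Lcal u$ for a function $u$ on the inner surface, and adding $uN_t$ to $W_1$ is compatible with \eqref{eq:matching}. After this addition both symbols vanish. Finally average over $\iota$.
\end{proof}

Condition \eqref{eq:obstruction} will come from a conservation law. Near $\gamma$, a map $X\in\Acal^1$ is defined on a region of $S^1\times\Omega$. This region is foliated by the leaves of $dt=\ep\,dh$, and $\Sigma_m$ is one of them. Decompose $\partial_tX=ZN+T$ along the leaves, and let $dA$ be their area form, regarded as a form on $\Omega$ depending on $t$. For a map of $(s,t)$ alone we have $Z=0$ and $dt(T)=1$. Hence $Z$ and $1-dt(T)$ belong to $\Scal$, and
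\[
J_X(\ep,t)=\ep^{-2}\int_\Omega\big(1-dt(T)\big)\,dA
\]
is smooth up to $\ep=0$. Its value at $\ep=0$ depends only on the inner surface, up to translation.

\begin{lemma}\label{lem:conservation}
We have $\partial_tJ_X=-\ep^{-2}\int_\Omega HZ\,dA$. If $X$ is adapted, then $J_X(0,t)=|\gamma'(t)|^2I(t)$.
\end{lemma}

\begin{proof}
Translation in $t$ permutes the leaves, so the first variation formula gives $\partial_t\,dA=-HZ\,dA+d_{\mathrm{leaf}}(i_TdA)$. Here $d_{\mathrm{leaf}}=d_y+\ep\,dh\wedge\partial_t$, and $\ep\,dh\wedge i_TdA=dt(T)\,dA$. Thus
\[
\partial_t\big((1-dt(T))\,dA\big)=-HZ\,dA+d_y(i_TdA).
\]
Integrate over $\{\ep\rho\leq2s_0\}$. There is no boundary term, because $i_TdA$ is a multiple of $d\rho$ near the boundary.

If $X$ is adapted and $\ep=0$, then $T$ is the tangential part of the constant vector $\gamma'$ on a minimal surface, so it is divergence free. The integrand becomes $N_3^2+d\tilde h_t(T)$. The second term integrates to zero since $\tilde h_t$ has compact support.
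\end{proof}

\begin{proposition}\label{prop:approximate}
For every $j\geq1$ there is an adapted $X$ with $H(X)\in\ep^j\Bcal$ and $\partial_tJ_X=O(\ep^j)$.
\end{proposition}

\begin{proof}
For $j=1$ any adapted map works, by \eqref{eq:parametrization}. Suppose that $X$ works for $j$, and write $H(X)=-\ep^j\psi$. The leading term of $Z$ is $\inner{N_t}{\gamma'}$, so Lemma~\ref{lem:conservation} gives
\[
\partial_tJ_X=\ep^{j-1}\int\psi^i\inner{N_t}{\gamma'}\,dA_t+O(\ep^j).
\]
Hence \eqref{eq:obstruction} holds. By Lemma~\ref{lem:step} and \eqref{eq:taylor} there is an adapted $\widetilde X=X+\ep^jW$ with $H(\widetilde X)\in\ep^{j+1}\Bcal$. Since $J_{\widetilde X}=J_X+O(\ep^j)$, we have $\partial_tJ_{\widetilde X}=\ep^jb'(t)+O(\ep^{j+1})$ for an even function $b$ of mean zero.

Let $a$ be the odd function with $2J_0a'=-b$. Let $X^\lambda$ be a smooth family of maps adapted to the same network and the same towers, but with $\gamma$ reparametrized by $t\mapsto t+\lambda a(t)$ and the collars reparametrized accordingly. Then
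\[
H(X^\lambda)\in\ep\Bcal,\qquad J_{X^\lambda}(0,t)=(1+\lambda a')^2J_0 .
\]
Put $W^a=\partial_\lambda X^\lambda|_{\lambda=0}$. The maps $\widetilde X$ and $X^0$ have the same outer limit and, up to translation, the same inner surfaces. Therefore $H'(\widetilde X)W^a\in\ep\Bcal$, and adding $\ep^jW^a$ to $\widetilde X$ changes $J$ by $2\ep^jJ_0a'+O(\ep^{j+1})$. So $\widetilde X+\ep^jW^a$ works for $j+1$.
\end{proof}

\subsection{The Jacobi operator}
Fix an adapted $X$ with $H(X)\in\ep^8\Bcal$. Formula \eqref{eq:linearization} with $W=\partial_tX$ gives
\begin{equation}\label{eq:Z}
\Lcal Z=O(\ep^6).
\end{equation}
Norms without a subscript are taken in $L^2(\Sigma_m)$.

\begin{proposition}\label{prop:inverse}
For large $m$, every smooth symmetric $\phi$ vanishing on $\partial\Sigma_m$ satisfies $\|\phi\|\leq C\|\Lcal\phi\|$.
\end{proposition}

\begin{proof}
Each cell of $\Omega$ lifts to $m$ cells of $\Sigma_m$. On such a cell $\sigma$ the function $t$ varies by $O(\ep)$; pick a value $t_\sigma$. Write $\sigma\sim\tau$ if two cells share an arc. Cells with $|t_\sigma-t_\tau|=O(\ep)$ are joined by a chain of boundedly many adjacent cells. Put $L=\ep^{-1/2}$, identify $\sigma_L$ with a truncated cell of $Y_{t_\sigma}$, and let $\Sigma^{\mathrm{out}}$ be the complement of all the $\sigma_L$.

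The function $Z_0=\chi_0\inner{N_t}{\gamma'}$ vanishes on the boundaries of the cells, and $Z-Z_0\in\ep\Scal$. Choose a partition of unity $\xi_\sigma(t)$, supported where $|t-t_\sigma|\leq C\ep$, with $|\xi_\sigma'|\leq C/\ep$. Make all these choices invariant under $\iota$. The Lipschitz functions
\[
\zeta_\sigma=Z_0\mathbf 1_\sigma+\xi_\sigma(Z-Z_0)
\]
have sum $Z$. The matrix $\int_{\sigma_L}\zeta_\tau\,dA_G$ is a uniformly invertible diagonal matrix plus a banded matrix of size $O(\ep)$. So there is a unique decomposition
\[
\phi=v+z,\qquad z=\sum_\sigma a_\sigma\zeta_\sigma,\qquad\int_{\sigma_L}v\,dA_G=0\ \text{ for all }\sigma .
\]
Let $V_\sigma$ be given by Lemma~\ref{lem:cell}, and put $u_\sigma=v-\inner{V_\sigma}{N_{t_\sigma}}$. Define
\begin{gather*}
E=\sum_\sigma\|u_\sigma\|_\sigma^2+\int_{\Sigma^{\mathrm{out}}}|\nabla v|^2,\qquad
B=\ep\sum_\sigma|V_\sigma|^2+\|v\|^2,\\
[a]^2=\sum_{\sigma\sim\tau}(a_\sigma-a_\tau)^2 .
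\end{gather*}
Along a common arc of two cells the normal traces an arc of the equator, and a horizontal vector is determined by its products with these normals. Taking traces on a fixed compact part of that arc gives
\begin{equation}\label{eq:neighbors}
|V_\sigma-V_\tau|\leq C\big(\|u_\sigma\|_\sigma+\|u_\tau\|_\tau+\ep|V_\sigma|\big),\qquad\sigma\sim\tau .
\end{equation}

\begin{claim}\label{claim:one}
There is a fixed compact subsurface $S'\subset S$, disjoint from the edges, with $E+B\leq CQ(v,v)+C\|v\|^2_{L^2(S')}$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:one}]
Rescale $\sigma_L$ by $\ep^{-1}$. Its metric differs from that of the inner surface at $t_\sigma$ by $O(\ep(1+\rho))$. Its Jacobi potential differs by $O(\ep e^{-\rho/2}+\ep^2)$. Since $\nabla N_{t_\sigma}$ is decaying, \eqref{eq:hardy} shows that the contribution of $\sigma_L$ to $Q(v,v)$ differs from $Q_\sigma(v)$ by at most $C\ep^{1/2}\|u_\sigma\|_\sigma^2+C\ep|V_\sigma|^2$. On $\Sigma^{\mathrm{out}}$ the potential is bounded. So Lemma~\ref{lem:cell} gives
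\begin{equation}\label{eq:garding}
Q(v,v)\geq cE-CB .
\end{equation}

The limit normals of the ends span $\C$. Together with \eqref{eq:hardy} and \eqref{eq:neighbors}, this gives
\[
\ep\sum_\sigma|V_\sigma|^2+\sum_\sigma\int_{\sigma_L}v^2\leq C\int_{\{\rho=L\}}v^2\,dt+C\ep^{1/2}E .
\]
Let $S'=S\setminus\{s<\delta/2\}$. For $\ep^{1/2}\leq s\leq\delta$, integration across each collar gives
\[
\int v(s,t)^2dt\leq C\delta E+C\delta^{-1}\|v\|_{L^2(S')}^2 .
\]
Hence $B\leq C(\delta+\ep^{1/2})E+C\delta^{-1}\|v\|^2_{L^2(S')}$. Fix $\delta$ small and use \eqref{eq:garding}.
\end{proof}

\begin{claim}\label{claim:two}
We have $\|z\|\leq C[a]$, $|Q(z,z)|\leq C\ep[a]^2$ and $[a]^2\leq C(E+B+\|\Lcal\phi\|^2)$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:two}]
The reflection preserves $\phi N$ and reverses $ZN$. So $a_{\iota\sigma}=-a_\sigma$, and $a$ has mean zero along each junction. The discrete Poincar\'e inequality gives $\sum a_\sigma^2\leq C\ep^{-2}[a]^2$. Since $\|\zeta_\sigma\|=O(\ep)$, the first estimate follows.

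On a tower, $N_3$ is a Jacobi field vanishing on the boundaries of the cells. So the second variation vanishes on the span of the functions $N_3\mathbf 1_\sigma$. Hence the banded matrix $Q(\zeta_\sigma,\zeta_\tau)$ has entries $O(\ep)$. Since $\sum\zeta_\tau=Z$,
\[
Q(z,z)=-\frac12\sum_{\sigma,\tau}Q(\zeta_\sigma,\zeta_\tau)(a_\sigma-a_\tau)^2+\sum_\sigma a_\sigma^2\,Q(\zeta_\sigma,Z).
\]
The second estimate now follows from \eqref{eq:Z}.

For $\sigma\sim\tau$ let $\varphi\geq0$ be a bump function, of fixed size in $\Omega$, centered at an interior point of a common arc. On a hemisphere, Green's formula gives $\int\inner{\nabla|N_3|}{\nabla\varphi}-2|N_3|\varphi=-\int_\partial\varphi$. Writing $z=a_\sigma Z+\sum_{\tau'}(a_{\tau'}-a_\sigma)\zeta_{\tau'}$, we obtain
\[
|Q(z,\varphi)|\geq c|a_\tau-a_\sigma|-C\ep\sum_{\tau'}|a_{\tau'}-a_\sigma|-C\ep^6|a_\sigma|,
\]
where $\tau'$ runs over boundedly many nearby cells. Since $\inner{V_\sigma}{N_{t_\sigma}}$ is a Jacobi field of the tower, \eqref{eq:neighbors} gives
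\[
|Q(v,\varphi)|\leq C\big(\|u_\sigma\|_\sigma+\|u_\tau\|_\tau+\ep|V_\sigma|\big).
\]
Finally $Q(z,\varphi)+Q(v,\varphi)=-\int\varphi\Lcal\phi$. Squaring and summing over adjacent pairs gives the third estimate.
\end{proof}

Now test the equation with $v-z$. The cross terms cancel, so
\[
Q(v,v)=Q(\phi,v-z)+Q(z,z)\leq\|\Lcal\phi\|\big(\|v\|+\|z\|\big)+C\ep[a]^2 .
\]
On $S'$ the functions $\zeta_\sigma$ and their gradients are exponentially small in $m$. The two claims therefore give
\begin{equation}\label{eq:compact}
\|\phi\|+\|\phi\|_{H^1(S')}\leq C\|\Lcal\phi\|+C\|\phi\|_{L^2(S')} .
\end{equation}

If the proposition fails, there are $\phi_m$ with $\|\phi_m\|=1$ and $\|\Lcal\phi_m\|\to0$ along a sequence $m\to\infty$. By \eqref{eq:compact} a subsequence converges in $L^2(S')$ to some $\phi_\infty\neq0$. Choose a smooth symmetric $\psi$, supported in the interior of $S'$, with $\int\psi\phi_\infty\neq0$. Let $W$ be given by Lemma~\ref{lem:step}. Elements of $\ep\Bcal$ have $L^2$ norm $O(\ep^{1/2})$, so $\|\Lcal\inner WN-\psi\|\to0$ by \eqref{eq:linearization}. Hence
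\[
\int\psi\phi_m=\int\inner WN\Lcal\phi_m+o(1)\longrightarrow0,
\]
which is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:glue}}
Rescale by $\ep^{-1}$. The surface then has uniformly bounded geometry, area $O(\ep^{-2})$, and mean curvature $O(\ep^8)$ in $C^{0,\alpha}$. By Proposition~\ref{prop:inverse}, its Dirichlet Jacobi operator on symmetric fields has an inverse of norm $O(\ep^{-2})$ in $L^2$. By Schauder estimates the inverse has norm $O(\ep^{-3})$ from $C^{0,\alpha}$ to $C^{2,\alpha}$. The nonlinear terms in the mean curvature of a normal graph are uniformly quadratic. So the contraction principle gives a symmetric minimal graph $X_m$ of size $O(\ep^5)$ in $C^{2,\alpha}$. The linearization at $X_m$ is still invertible, so $X_m$ is nondegenerate. Elliptic regularity gives (1).

On the $j$-th collar, $X_m=\gamma(t)+s|\gamma'|e_j+O(s^2+\ep)$, and $dX_m$ is close to $dF$ where $\rho$ is large. In (2) the $e_j$ are distinct. So if the collars are thin, all multiple points in question occur at bounded $\rho$. There the rescaled surfaces converge in $C^2$ to towers. A sequence of double or triple points converges to a double or triple point of a tower, together with the tangent planes. This proves (2). \qed

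%====================================================================
\section{Extension of Embedded Minimal Surfaces}\label{sec:extension}

Suppose that a surface in $\T_r$ has a boundary circle $\{p\}\times S^1$ with $p\in\partial D_r$. Its outward conormal along this circle is a family of vectors in $T_pP$. Let $\alpha(\theta)$ be their angle with the positive tangent of $\partial D_r$.

\begin{definition}
Let $0<\beta<1$. A compact connected embedded minimal surface $\Sigma\subset\T_r$ is \emph{$(r,\beta)$-admissible} if
\begin{itemize}
\item it is symmetric and nondegenerate;
\item $\Sigma\cap\partial\T_r=\partial\Sigma$ is a nonempty union of circles $\{p\}\times S^1$;
\item on each of these circles $\beta<\alpha<\pi-\beta$ and $\max\alpha-\min\alpha<\eta(\beta/4)/4$, where $\eta$ is the function in Lemma~\ref{lem:chain}.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:extension}
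There is a constant $C_0$ with the following property. Let $R/2\leq r<r'<R$ and $\delta=r'-r$, and let $\Sigma$ be $(r,\beta)$-admissible with $\beta^2\leq\delta$. Let $r^-<r$ and $\beta_0>0$. Let $\Sigma^-$ be $\Sigma$ minus a collar of $\partial\Sigma$ whose closure misses $\T_{r^-}$. Then there are $\beta'<\beta_0$ and an $(r',\beta')$-admissible surface $\Sigma'$ such that:
\begin{enumerate}
\item $\Sigma'$ contains a normal graph over $\Sigma^-$, as small as we wish in any $C^j$ norm. The rest of $\Sigma'$ has positive genus and misses $\T_{r^-}$.
\item There is a finite union $I\subset(r,r')$ of closed intervals, of total length at least $\delta/2$, such that $|\nabla^{\Sigma'}d|<C_0\sqrt\delta$ wherever $d\in I$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\eta=\eta(\beta/4)$. The \emph{slope} of a direction is its angle with the positive tangent of the circle $d=\text{const}$.

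\smallskip
\noindent\textbf{Step 1: a planar diagram.}
From each boundary point $p$ draw a geodesic polygonal path leading outward to $\partial D_{r'}$. Its initial slope lies in $(\max\alpha-\eta/2,\min\alpha)$. At each corner the slope decreases by a positive amount less than $\eta/2$. All slopes exceed $\beta/2$, and the last segment starts with slope less than $\beta$. All segments but the last are extremely short. We call $p$ and the corners \emph{vertices}. They lie in $D_{r+\delta/4}$.

Through each vertex draw two distinct geodesic chords $B$ and $C$ of $D_{r'}$, making angles less than $\beta/4$ with the circle $d=\text{const}$. We take these angles so small that the chords stay in $\{d>\max(r^-,r-\delta,R/4)\}$, and that their bands meet $\Sigma$ only along the boundary circle, if any, through which they were drawn. This is possible because $D_r$ is strictly convex and $\Sigma$ is transverse to $\partial\T_r$.

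Choose the directions of the last segments and of the chords one at a time, avoiding finitely many values. Then no vertex lies on any further segment, all other intersections are transverse double points, and the endpoints on $\partial D_{r'}$ are distinct. Choose $\beta'<\min(\beta_0,1)$ so that the slopes at these endpoints lie in $(\beta',\pi-\beta')$.

By \eqref{eq:convex}, $\dot d^{\,2}\leq\beta^2+C\delta\leq(1+C)\delta$ along the chords and the last segments. Choose $I\subset(r+\delta/4,r')$, of length at least $\delta/2$, avoiding the values of $d$ at the double points.

\smallskip
\noindent\textbf{Step 2: balancing.}
Take as faces $\Sigma$, the bands over the segments of the paths, and the bands over the half chords. The junctions are the circles over the vertices. At a junction let $e_0$ be the conormal of the incoming face, which is $\Sigma$ or a band of the path, and let $e_\infty$ be that of the outgoing band. Let $b$ be the sum of the two conormals coming from $B$, and $c$ the sum of the two coming from $C$. We seek a deformation with minimal faces and the same outer boundary which satisfies
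\begin{equation}\label{eq:weighted}
\tau(e_0+e_\infty)+b+c=0
\end{equation}
at each junction.

For $\tau=0$ the undeformed configuration is a solution, and the linearized problem is triangular. Indeed the normals $\nu_B,\nu_C$ of the chords are independent, so the linearization of \eqref{eq:weighted} prescribes the jumps of the normal derivatives across the junction on the two whole bands over $B$ and $C$. These bands are strictly stable, so their normal displacements are uniquely determined. They determine the displacement of the junction. What remains are Dirichlet problems on $\Sigma$ and on the bands of the paths, and these are uniquely solvable. The implicit function theorem therefore solves \eqref{eq:weighted} for $\tau=1/\ell$, for all large integers $\ell$. The linearization stays invertible, and the solutions tend to the undeformed configuration as $\ell\to\infty$.

Take $\ell$ copies of each face over a half chord. By \eqref{eq:weighted} this is a minimal network. For a variation in the kernel of \eqref{eq:network operator}, the difference between two copies is a Jacobi field with zero boundary values on a strictly stable face, so it vanishes. The variation then solves the linearization of the weighted problem, so it is trivial. Thus the network is nondegenerate.

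\smallskip
\noindent\textbf{Step 3: the junctions carry good towers.}
At a junction put $\Delta=-e_\infty-e_0=\ell(b+c)$. For large $\ell$ we have $0<|\Delta|<\eta/2$. The sum of two unit vectors is orthogonal to their difference. Hence as $\ell\to\infty$ the vectors $\ell b$ and $\ell c$ converge to the two terms of the decomposition $\Delta=x\nu_B+x'\nu_C$ in the undeformed configuration. Orient $\nu_B$ and $\nu_C$ outward. Both have negative products with $e_0$ and with $-e_\infty$, while $\Delta$ is orthogonal to $e_0-e_\infty$. So $x$ and $x'$ are nonzero and have opposite signs, for every $\theta$. Name the chords so that $x>0$.

Put $k=2\ell$. Let $e_j^\pm$ be the conormals coming from $B$ for odd $j$ and from $C$ for even $j$, with $e_j^+$ to the left of $e_0$. Then
\[
\Phi_{2j}=e_0+\frac j\ell\Delta,\qquad\Phi_{2j+1}=\Phi_{2j}+b .
\]
The points $\Phi_{2j}$ lie on the chord of the unit circle from $e_0$ to $-e_\infty$. So $\ell\inner{\Phi_{2j}}b$ is bounded above by a negative constant, while $|b|^2=O(\ell^{-2})$. Hence (a) and (b) of Lemma~\ref{lem:chain} hold for large $\ell$, with $\beta/4$ in place of $\beta$.

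Now separate the $\ell$ copies of each face by moving their outer circles very slightly along $\partial\T_{r'}$, each one farther than the preceding one toward the side opposite to $e_0$. The network persists and stays nondegenerate, and (a) and (b) still hold. Two copies are graphs over a common domain, in a transverse direction tangent to $\partial\T_{r'}$. They agree along the junction and are strictly ordered on the outer boundary. Their difference solves a linear equation close to the Jacobi equation of a strictly stable band. By the maximum principle and the Hopf lemma, they meet only along the junction, and their conormals there are strictly ordered. This is (c).

\smallskip
\noindent\textbf{Step 4: two desingularizations.}
Theorem~\ref{thm:glue} gives a smooth nondegenerate immersed minimal surface. It has multiple points of two kinds. Near the junctions they are described by Theorem~\ref{thm:glue}(2). Near a double point of the diagram, two families of sheets cross transversally, and the sheets of each family are disjoint. In both cases there are no triple points, and the double curves are closed curves in the interior on which $d\theta\neq0$.

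Such a curve meets $\{\theta=0\}$, so it is invariant under $\iota$. The reflection has exactly two fixed points on it, so it is a graph over $S^1$. At the fixed points both tangent planes contain $\partial_\theta$, so $\iota$ preserves each sheet and each side of the curve in it. Cutting the surface along the double curves therefore gives a minimal network, with conormals $\pm e,\pm e'$ at each junction. The linearized balancing condition says that a Jacobi field of this network has no corner on either sheet. So the network is nondegenerate. Its junctions carry Scherk towers, and a second application of Theorem~\ref{thm:glue} gives a connected embedded surface $\Sigma'$.

We choose in turn $\ell$ large, the separation small, and the two values of $m$ large. Away from the circles over the vertices and the double points, every sheet of $\Sigma'$ is then as close as we wish to $\Sigma$ or to a band of the diagram. This gives (2) and the graph in (1). It also shows that $\Sigma'$ is $(r',\beta')$-admissible, because $\alpha$ is constant on the boundary of a band. Finally $m$ periods of a tower have genus $k(m-1)>0$.
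\end{proof}

%====================================================================
\section{Complete Bounded Minimal Hypersurfaces}\label{sec:complete}

\subsection{Proof of Theorem~\ref{thm:three}}
Put $r_j=R-R/(2j)$ and $\delta_j=r_{j+1}-r_j=R/(2j(j+1))$. The band $\Sigma_1$ over a diameter of $D_{r_1}$ is $(r_1,\beta_1)$-admissible for every small $\beta_1$. Proposition~\ref{prop:extension} gives inductively $(r_j,\beta_j)$-admissible surfaces $\Sigma_j$ with $\beta_j^2\leq\delta_j$, and sets $I_j\subset(r_j,r_{j+1})$. At step $j$ we take $r^->\max I_{j-1}$, and we take $\Sigma_j^-$ to contain the graph over $\Sigma_{j-1}^-$ in its interior.

Each graph can be chosen as small as we wish once all the earlier surfaces are fixed. We can therefore arrange the following for every $j$:
\begin{itemize}
\item the successive images of $\Sigma_j^-$ converge smoothly to an embedding;
\item everything added at step $j$ or later stays outside $\T_{r_{j-1}}$;
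\item the gradient bound on $\{d\in I_j\}$ holds on all later surfaces, with $2C_0$ in place of $C_0$.
\end{itemize}
The increasing union $\Sigma$ of these limits is a connected minimal surface of infinite genus, without boundary, properly embedded in $D_R\times S^1$.

Along a divergent path in $\Sigma$ we have $d\to R$. So the path passes through all the levels in $I_j$ for every $j\geq j_0$, and its length is at least
\[
\sum_{j\geq j_0}\frac{\delta_j/2}{2C_0\sqrt{\delta_j}}=\frac1{4C_0}\sum_{j\geq j_0}\sqrt{\delta_j}=\infty .
\]
Hence $\Sigma$ is complete. \qed

\subsection{Proof of Theorem~\ref{thm:main}}
A small ball in any of the three spaces is isometric to $\{|x|<\varepsilon\}\subset\R^{n+1}$ with a metric $\Lambda(|x|)^2|dx|^2$. Write
\[
x=(ue^{\ii\theta},v\xi)\in\C\times\R^{n-1},\qquad\xi\in S^{n-2},
\]
and let $P=\{u>0,\ v>0,\ u^2+v^2<\varepsilon^2\}$. For $n=2$ we keep only the point $\xi=1$ of $S^0$. For a surface $\Sigma\subset P\times S^1$, the volume of $\Sigma\times S^{n-2}$ is a constant multiple of the area of $\Sigma$ in the metric
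\[
g=(\Lambda v)^{n-2}\Lambda^2\,(du^2+dv^2+u^2d\theta^2).
\]
The mean curvature of $\Sigma\times S^{n-2}$ is invariant under $\mathsf O(n-1)$, so it vanishes exactly when $\Sigma$ is minimal for $g$ \cite{HL71}.

The metric $g$ has the form \eqref{eq:metric}. Let $\Sigma$ be given by Theorem~\ref{thm:three}, and put $U=D_R\times S^1\times S^{n-2}$. Then $\Sigma\times S^{n-2}$ is a connected minimal hypersurface, properly embedded in $U$. It is complete because $\Lambda v$ is bounded above and below by positive constants on $\overline D_R$. \qed

%====================================================================
\section{Technical Lemmas}\label{sec:technical}

\subsection{Lemmas for \S\ref{sec:glue}}
The Neumann eigenvalues of a hemisphere are $0,2,2,6,\dots$, and the first three eigenfunctions are $1,N_1,N_2$.

\begin{proof}[Proof of Lemma~\ref{lem:cell}]
Choose $V$ so that $u=v-\inner VN$ is orthogonal to $N_1$ and $N_2$ in $L^2(\sigma_L,dA_G)$. Then $\int u\,dA_G=O(e^{-2L}|V|)$. By Green's formula, the terms of $Q_\sigma(v)$ which involve $\inner VN$ are integrals over $\{\rho=L\}$. By \eqref{eq:hardy} they are at most $Ce^{-L}(|V|^2+L^{1/2}|V|\,\|u\|_\sigma)$. So it suffices to show that
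\[
Q_\sigma(u)+C\Big(\int u\,dA_G\Big)^2\geq c\|u\|_\sigma^2
\]
for large $L$ and all $u$ orthogonal to $N_1,N_2$.

If this fails, there is a sequence with $L\to\infty$, $\|u\|_\sigma=1$, $\int u\,dA_G\to0$ and $\limsup Q_\sigma(u)\leq0$. A subsequence converges weakly in $H^1_{\mathrm{loc}}$, and by \eqref{eq:hardy} strongly in $L^2(dA_G)$. The limit is an $H^1$ function on the hemisphere, orthogonal to $1,N_1,N_2$, with $Q_\sigma\leq0$. So it is zero. But then $Q_\sigma(u)\to1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tower jacobi}]
By conformal invariance the equation becomes $(\Delta+|\nabla N|^2)u=\tilde\psi$ on the compact sphere, where $\tilde\psi\in L^p$ for every $p<2$. We first find the kernel.

Write an element $u$ of the kernel as $v+z$, where $z$ is a multiple of $N_3$ on each cell and $v$ has spherical mean zero on each cell. Then $z\in H^1$ and $Q(z,z)=0$, so $0=Q(u,v-z)=Q(v,v)$. Every cell contributes nonnegatively to $Q(v,v)$. Hence $v$ is a combination of $N_1$ and $N_2$ on each cell, and by unique continuation $u$ is a combination of $N_1,N_2,N_3$.

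The Fredholm alternative now gives a unique solution $u\in W^{2,p}$ orthogonal to the kernel. It is H\"older continuous of every order less than $1$ at the punctures. Interior estimates on the ends give the decay of its derivatives. The kernel has constant dimension, so $u$ depends smoothly on parameters, and the same estimates apply to its derivatives in them.
\end{proof}

\subsection{The lemma for \S\ref{sec:extension}}

\begin{proof}[Proof of Lemma~\ref{lem:chain}]
We may assume $e_0=1$. All constants below depend only on $\beta$.

\smallskip
\noindent\textbf{Step 1: the Weierstrass data.}
The parameters are $x_1,\dots,x_{k-1}$ and $\vartheta_1,\dots,\vartheta_k$. They range over a complex neighborhood, of fixed small radius in the maximum norm, of the real set
\[
x_j\leq\log\eta,\qquad\beta/2\leq\vartheta_j\leq\pi-\beta/2 .
\]
Put $\lambda_j=e^{x_j}$, $s_1=1$, $s_{j+1}=s_j/\lambda_j$, and
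\[
\varsigma_j=(-1)^{j-1},\qquad\kappa_j=\tan(\vartheta_j/2)^{\varsigma_j},\qquad p_j=s_j\kappa_j,\qquad q_j=s_j/\kappa_j .
\]
The circles $\Gamma_j=\{|w|^2=|s_js_{j+1}|\}$ cut the sphere into $k$ regions. On the $j$-th region use the coordinate $\zeta=w/s_j$. The terms of \eqref{eq:omega} with index $l\neq j$ differ from constants by amounts which decrease geometrically in $|l-j|$. Therefore
\[
\omega=\varsigma_j\bigg(-\frac{\zeta^2+1}{(\zeta-\kappa_j)(\zeta+1/\kappa_j)}+O(\eta^{1/2})\bigg)\frac{d\zeta}\zeta .
\]
By Rouch\'e's theorem, $\omega$ has zeros $z_j=\ii\varsigma_js_j(1+O(\eta^{1/2}))$ and $z_j^*=-\ii\varsigma_js_j(1+O(\eta^{1/2}))$. These are all its zeros. Put
\[
G=\prod_j\frac{1-w/z_j}{1-w/z_j^*},\qquad c_j=\prod_{l\leq j}\frac{z_l^*}{z_l}.
\]
For real parameters $z_j^*=\bar z_j$. On the $j$-th region, away from $\zeta=\pm\ii$,
\begin{equation}\label{eq:G local}
G=c_{j-1}\,\frac{1+\ii\varsigma_j\zeta}{1-\ii\varsigma_j\zeta}\,\big(1+O(\eta^{1/2})\big).
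\end{equation}
For real parameters, the derivative of $\arg G$ along the real axis therefore has sign $\varsigma_j$ at $p_j$ and at $-q_j$. These signs alternate. So $G$ has a critical point in each of the intervals $(p_j,p_{j+1})$ and $(-q_{j+1},-q_j)$. Since $G$ has degree $k$, these are all its critical points and they are simple. Thus we have a tower.

\smallskip
\noindent\textbf{Step 2: prescribing the directions.}
Let $\hat e_j^+$ be the residue of $G\omega$ at $-q_j$ for odd $j$ and at $p_j$ for even $j$. Let $\hat e_j^-$ be the residue at the other of these two points. Define $\hat\Phi_j$ from them as in the statement. A star denotes the corresponding quantity for $\omega/G$, which for real parameters is the complex conjugate.

Let $\langle u\rangle=\frac{(-1)^j}{2\pi\ii}\oint_{\Gamma_j}u\,\omega$, so that $\langle1\rangle=1$ and $\hat\Phi_j=(-1)^j\langle G\rangle$. On $\Gamma_j$ we have $G=c_j(1+\varphi)$, where
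\[
\varphi=-2\ii\varsigma_j\Big(\frac{s_j}w+\frac w{s_{j+1}}\Big)+O\big(|\lambda_j\eta|^{1/2}\big).
\]
Hence $\langle\varphi\rangle=O(|\lambda_j\eta|^{1/2})$ and $\langle\varphi^2\rangle=-8\lambda_j(1+O(\eta^{1/2}))$, and so
\[
\hat\Phi_j\hat\Phi_j^*=\langle1+\varphi\rangle\langle(1+\varphi)^{-1}\rangle=1-8\lambda_j\big(1+O(\eta^{1/2})\big).
\]
Also $\hat\Phi_{j-1}=\varsigma_jc_{j-1}(1+O(\eta^{1/2}))$. Evaluating \eqref{eq:G local} at the poles gives
\begin{equation}\label{eq:residues}
\hat e_j^\pm/\hat\Phi_{j-1}=\pm e^{\ii\vartheta_j}+O(\eta^{1/2}),
\end{equation}
and the starred formula holds with $e^{-\ii\vartheta_j}$. So the holomorphic map
\[
\Psi(x,\vartheta)=\bigg(\log\frac{1-\hat\Phi_j\hat\Phi_j^*}8,\ \ \frac1{2\ii}\log\frac{\hat e_j^+\,\hat\Phi_{j-1}^*}{\hat e_j^{+*}\,\hat\Phi_{j-1}}\bigg)_j
\]
differs from the identity by $O(\eta^{1/2})$ in the maximum norm. By Cauchy's estimate the same holds for its derivative on a smaller neighborhood. For small $\eta$ the contraction principle gives unique real parameters with
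\[
\Psi(x,\vartheta)=\Big(\log\frac{1-|\Phi_j|^2}8,\ \arg\frac{e_j^+}{\Phi_{j-1}}\Big)_j ,
\]
and they depend smoothly on the data. Hypotheses (a) and (b) place the right side in the real set of Step~1.

Thus $|\hat\Phi_j|=|\Phi_j|$ for all $j$; for $j=k$ both sides equal $1$. Suppose that $\hat\Phi_{j-1}=\Phi_{j-1}$. Then $\hat e_j^+=e_j^+$. Exactly two unit vectors $e$ satisfy $|\Phi_{j-1}+e_j^++e|=|\Phi_j|$, one near $-e_j^+$ and one near $-\Phi_{j-1}$. Both $e_j^-$ and $\hat e_j^-$ are the first one, by (a) and \eqref{eq:residues}. By induction the tower has the prescribed wing directions.

\smallskip
\noindent\textbf{Step 3: multiple points.}
Let $o(1)$ denote a quantity tending to $0$ with $\eta$, uniformly in $k$. By Step~1, on the $j$-th region $dY$ agrees up to relative error $o(1)$ with the differential of a Scherk tower with wings $\pm e_0,\pm e_j^+$. So $Y$ consists of the following pieces.
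\begin{itemize}
\item There are $k$ cores, each $C^1$ close to a large compact piece of an embedded Scherk tower. They are centered over points $b_j\in\C$, and for $j<l$ we have $b_l-b_j=-d_{jl}(e_0+o(1))$, where $d_{jl}=\log(s_l/s_j)\geq\log(1/\eta)-C$.
\item Strips join consecutive cores. Like the wings $e_0$ and $e_\infty$, they are graphs of small slope over the vertical plane through $e_0$. These pieces and the cores form an embedded spine.
\item On the side wings $f=b_j+\rho e_j^\pm+O(1)$, and the tangent planes are within $Ce^{-\rho}$ of the vertical plane through $e_j^\pm$. These bounds are uniform because the Weierstrass data are uniformly controlled on fixed disks about $\zeta=\kappa_j$ and $\zeta=-1/\kappa_j$.
\end{itemize}
By (b), a side wing does not return to the spine, and wings on opposite sides do not meet. By (c), two wings on the same side whose indices have the same parity diverge, so they stay at distance at least $c\,d_{jl}-C>0$. Among three wings on one side, two have the same parity. So there are no triple points.

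Finally suppose that the wings $j<l$ on one side meet. The angle $\psi$ between their directions lies in $(0,\pi-2\beta)$. Taking cross products with the two directions shows that $\rho\psi\geq c\,d_{jl}$ on both wings at a common point. There the tangent planes are within $Ce^{-cd_{jl}/\psi}=o(1)\,\psi$ of two vertical planes which meet at angle $\psi$. So the intersection is transverse and almost vertical, and the tower is good.
\end{proof}

%====================================================================
\end{document}
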